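# Normal bundles of sufficiently positive embeddings are stable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the normal bundle of any smooth complex projective variety of dimension at least two, embedded by a sufficiently high power of an ample line bundle, is slope stable. The same holds for all higher conormal bundles. We also prove the corresponding statement for every curve of genus $g\ge2$, with a degree bound linear in $g$. This settles a 1992 conjecture of Ein and Lazarsfeld.

## 1. Introduction

All varieties are irreducible and defined over $\mathbb C$. Let $X$ be smooth and projective, let $p,q\colon X\times X\to X$ be the projections, and let $\Delta$ be the diagonal. For a line bundle $L$ and an integer $m\ge1$, put
$$R_m(L)=q_*(p^*L\otimes\mathcal I_\Delta^m)=\ker\big(H^0(L)\otimes\mathcal O_X\to\mathcal P^{m-1}(L)\big),$$
where $\mathcal P^{m-1}(L)$ is the bundle of principal parts. For very ample $L$, the bundle $R_1(L)$ is the syzygy bundle and $R_2(L)=\mathcal N^\vee\otimes L$, where $\mathcal N$ is the normal bundle of $X\subset\mathbb PH^0(L)$. We ask whether these bundles are stable when $L$ is sufficiently positive.

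### Previous results

For $m=1$ the answer is known. It is due to Ein–Lazarsfeld [EL] for curves, Ein–Lazarsfeld–Mustopa [ELM] for surfaces, and Rekuski [Re] in general.

For $m\ge2$ and $\dim X\ge2$, the results I know concern special varieties. Shang [Sh] proved that Veronese normal bundles are slope semistable, and Kleppe–Miró-Roig [KM] treated certain determinantal varieties. Caucci–Lahoz [CL] raised the problem for abelian varieties.

For curves, Ein and Lazarsfeld proved semistability in genus one. They conjectured that $R_m(L)$, which is their $R^{m-1}(L)$, is semistable on every curve of genus $g$ once $\deg L$ is large in terms of $g$ and $m$ [EL, Conjecture 4.2]. The progress on this includes the following.

- Ein–Niu [EN] proved an interpolation property in large degree, and semistability in the degree $(m^2+1)g+m-1$.
- Coskun–Smith [CS] proved (semi)stability of normal bundles of general Brill–Noether curves in large ranges.
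- Liu [Liu] proved that, for a *general* $L$ on a hyperelliptic curve, $\mathcal N$ is semistable exactly when $\deg L\ge4g+1$. Semistability follows for general pairs $(C,L)$ in that range.

See [CLV] for a survey.

### New results

**Theorem A.** *Let $X$ be a smooth projective variety of dimension $n\ge2$. Let $A$ be an ample line bundle, $P$ any line bundle, and $m\ge1$. For all sufficiently large $d$, the bundle $R_m(P\otimes A^d)$ is slope stable with respect to $A$. In particular, so is the normal bundle of $X\subset\mathbb PH^0(P\otimes A^d)$.*

**Theorem B.** *Let $C$ be any smooth projective curve of genus $g\ge2$, and let $L$ be any line bundle with*
$$\deg L\ge\big(m^4+\tfrac12m^2+1\big)g+m-1 .$$
*Then $R_m(L)$ is stable. In particular, the normal bundle of $C\subset\mathbb PH^0(L)$ is stable whenever $\deg L\ge19g+1$.*

Both theorems are new for $m\ge2$. Together with the known cases $g\le1$, Theorem B proves the Ein–Lazarsfeld conjecture. The constant $19$ is not claimed to be optimal, but hyperelliptic curves show that the bound must grow at least linearly in $g$.

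Theorem B also solves the problem in [CLV, §5] of proving that a general $\nu$-canonical curve has stable normal bundle for large $g$ and $\nu$. Stability holds for *every* $\nu$-canonical curve if $\nu\ge20$, or if $\nu\ge10$ and $g\ge21$.

### Method

Fulger and Murayama [FM] show that slopes of the direct images $q_*(p^*L(-m\Delta))$ and positivity of divisors on $C\times C$ control each other. They use known semistability results to produce nef classes. They also note that a destabilizing subbundle would give an effective determinantal divisor, but they prove no new case of semistability.

We also work on $C\times C$, and the Wronskian divisor in Lemma 1 resembles their determinantal divisor. A subsheaf of $R_m(L)$ gives a map of bundles on $C\times C$, which we test on the fibres of the *other* projection. This yields two estimates (§2). One of them leads to Theorem B (§3). The other, combined with Theorem B, gives Theorem A (§4).

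Twisting by a general line bundle in Lemma 2 follows the theta-divisor method of Raynaud [Ra]. Proposition 4 is modelled on the bound for the rank of a web [CG]. Lemmas 6 and 7 adapt differentiation in families [EKL] and Castelnuovo's hyperplane argument, in the spirit of Green's restriction theorem [Gr].

Throughout, $U(-Z)$ denotes the subspace of a linear series $U$ consisting of sections that vanish on the divisor $Z$. The product of two vector spaces means the span of all products.

## 2. Two estimates on $C\times C$

Let $C$ be a smooth projective curve of genus $g\ge1$, and let $F\subset R_m(L)$ be a subsheaf of rank $s$. The inclusion corresponds to a map
$$q^*F\longrightarrow p^*L(-m\Delta).\tag{1}$$
For all but finitely many $y\in C$, the fibre of $F$ at $y$ injects into $H^0(L)$. Its image is an $s$-dimensional space $F_y\subset H^0(L(-my))$. Define the *defect* of $F$ by
$$\delta(F)=-\deg F-ms .$$

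If $\deg L\ge2g-1+m$, then $H^0(L)\otimes\mathcal O_C\to\mathcal P^{m-1}(L)$ is surjective. Its target has a filtration with quotients $L\otimes K_C^i$ for $0\le i<m$. Hence
$$\operatorname{rk}R_m(L)=\chi(L)-m,\qquad\delta(R_m(L))=m^2g.\tag{2}$$

**Lemma 1.** *We have $\delta(F)\ge0$. For general $y\in C$ and every integer $t$ with $0\le t\le s-\delta(F)$,*
$$\dim F_y(-(m+t)y)=s-t,$$
*where $F_y$ is regarded as a subspace of $H^0(L)$.*

*Proof.* We may assume $s>0$. Write a local frame of $F$ as $f_1(x,y),\dots,f_s(x,y)$. The Wronskians $\det(\partial_x^{\,j-1}f_i)$ glue to a nonzero section of
$$p^*\big(L^s\otimes K_C^{s(s-1)/2}\big)\otimes q^*(\det F)^{-1}.$$
Let $\Gamma$ be its divisor, and let $w$ be the multiplicity of $\Delta$ in $\Gamma$. Intersecting the effective divisor $\Gamma-w\Delta$ with the nef curve $\{x\}\times C$ gives $w\le-\deg F$.

For general $y$, let $m\le a_0<\dots<a_{s-1}$ be the vanishing orders of $F_y$ at $y$. The Wronskian of $F_y$ vanishes at $y$ to order $w=\sum(a_i-i)$. Therefore
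$$\sum_i(a_i-i-m)\le\delta(F).$$
The summands are nonnegative integers and are nondecreasing in $i$. So $\delta(F)\ge0$, and $a_i=m+i$ for $i<s-\delta(F)$. The dimension formula follows. ∎

Put $J=\operatorname{Pic}^{g-1-m}(C)$. For $M\in J$, define
$$Z_M=\{x\in C: H^0(M(mx))\ne0\}.$$

**Lemma 2.** *Fix a general $y\in C$. For general $M\in J$, the set $Z_M$ imposes at most $\delta(F)$ conditions on $F_y$.*

*Proof.* Restricting (1) to $\{x\}\times C$ and dualizing gives a map $\mathcal O_C(mx)\to F^\vee$. If $x\ne y$, its image in the fibre $F_y^\vee$ is spanned by evaluation at $x$.

Let $S\subset C$ be a finite set imposing independent conditions on $F_y$. Then $y\notin S$, and the map
$$\bigoplus_{x\in S}\mathcal O_C(mx)\longrightarrow F^\vee\tag{3}$$
is injective on the fibre at $y$. It is therefore injective as a map of sheaves.

First choose such a set with $|S|=s$. The cokernel of (3) is then torsion of length $\delta(F)$. For general $M$, the finitely many line bundles $M(mx)$ with $x\in S$ have degree $g-1$ and no cohomology. Thus $h^0(F^\vee\otimes M)=\delta(F)$.

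Now let $S'\subset Z_M$ impose independent conditions on $F_y$. Twisting (3) for $S'$ by $M$ gives
$$|S'|\le\sum_{x\in S'}h^0(M(mx))\le h^0(F^\vee\otimes M)=\delta(F).\qquad∎$$

## 3. Curves

Assume $g\ge2$ and put $N=m^2g$. We show that a general $Z_M$ imposes $N$ independent conditions on any given linear series of sufficiently large dimension.

Let $\Theta=W_{g-1}\subset\operatorname{Pic}^{g-1}(C)$ be the theta divisor. It is irreducible, and no nonzero translation preserves it. The incidence variety
$$I=\{(M,x)\in J\times C:x\in Z_M\}\cong\Theta\times C$$
is irreducible of dimension $g$.

We have $Z_M=a_M^{-1}(\Theta)$, where $a_M(x)=M(mx)$. Up to translation, $a_M$ is the Abel–Jacobi map followed by multiplication by $m$. So $\deg a_M^*\Theta=N$. By Kleiman transversality, $a_M^*\Theta$ is reduced for general $M$.

Thus $I\to J$ is finite étale of degree $N$ over a dense open set. On a small ball in that set, write $Z_M=x_1(M)+\dots+x_N(M)$ with each $x_i$ holomorphic. Using local coordinates on $C$, we regard the $x_i$ as functions.

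**Lemma 3.** *At a general $M$, the covectors $dx_1,\dots,dx_N$ span $T_M^\vee J$, and any two of them are linearly independent.*

*Proof.* Autoduality of the Jacobian gives $\mathcal O(Z_{M\otimes\xi})\cong\mathcal O(Z_M)\otimes\xi^{-m}$ for $\xi\in\operatorname{Pic}^0(C)$. So $M\mapsto\mathcal O(\sum x_i(M))$ has injective differential. Hence the $dx_i$ span.

The level set $\{x_i=x\}$ lies in the translate $\Theta-mx$, so $x_i$ is nonconstant. Suppose that $dx_i\wedge dx_j$ vanishes identically for some $i\ne j$. Near a general $M$, the level hypersurfaces of $x_i$ and $x_j$ then coincide. The irreducible divisors $\Theta-mx_i(M)$ and $\Theta-mx_j(M)$ share an open piece, so they are equal.

It follows that $\eta=\mathcal O(x_i(M)-x_j(M))$ is $m$-torsion, and hence independent of $M$. It is nontrivial because $x_i(M)\ne x_j(M)$. Translation by $\eta$ carries infinitely many points of the curve $W_1\subset\operatorname{Pic}^1(C)$ into $W_1$, so it preserves $W_1$. It therefore preserves $\Theta=W_1+W_{g-2}$, a contradiction. ∎

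We use the following linear analogue of Kneser's theorem. Give $\mathbb C^N$ the coordinatewise product, and for a subspace $B$ put $\operatorname{St}(B)=\{a\in\mathbb C^N:aB\subset B\}$.

**Theorem** (Mirandola–Zémor [MZ, Theorem 3.3]). *For nonzero subspaces $S,T\subset\mathbb C^N$,*
$$\dim ST\ge\dim S+\dim T-\dim\operatorname{St}(ST).$$

A subspace of $\mathbb C^N$ has *full support* if no coordinate vanishes identically on it. For $t\ge0$, define
$$\varphi(t)=\sum_{j\ge0}\max\{t-jg/2,\,0\}.$$

**Proposition 4.** *Let $U\subset H^0(C,L)$ be a subspace. If a general $Z_M$ imposes exactly $c<N$ conditions on $U$, then $\dim U\le\varphi(c)$.*

*Proof.* Fix a general $M$. Choose a coordinate $z_i$ and a trivialization of $L$ near each point $x_i(M)$. Taking the coefficients of $(z_i-x_i(M))^j$ identifies $U(-jZ_M)/U(-(j+1)Z_M)$ with a subspace $B_j\subset\mathbb C^N$. Then $\dim B_0=c$ and $\dim U=\sum_j\dim B_j$.

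Let $V\subset\mathbb C^N$ be the image of $T_MJ$ under $(dx_1,\dots,dx_N)$. By Lemma 3, $V$ has dimension $g$, and its projection to any two coordinates is surjective. We establish three properties.

*(a) $B_{j+1}V\subset B_j$.* The spaces $U(-(j+1)Z_{M'})$ have constant dimension for $M'$ near $M$. So any $u\in U(-(j+1)Z_M)$ extends to a holomorphic family $u_{M'}\in U(-(j+1)Z_{M'})$. Near $x_i(M)$, write
$$u_{M'}=(z_i-x_i(M'))^{j+1}\,b_i(z_i,M').$$
The derivative of this family along $v\in T_MJ$ lies in $U(-jZ_M)$. Its $i$-th coefficient is $-(j+1)\,dx_i(v)\,b_i(x_i(M),M)$. This proves (a).

*(b) Each nonzero $B_j$ has full support.* The function $(M,x)\mapsto\dim U(-jZ_M-x)$ is constant on a dense open subset of the irreducible variety $I$. The complement of that subset does not dominate $J$. So for general $M$ the function takes the same value at all $x\in Z_M$. Thus if one coordinate vanishes on $B_j$, all do.

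*(c) No $B_j$ contains a standard basis vector.* Apply the argument of (b) to $\dim U(-(Z_M-x))$. It shows that if $B_0$ contains one standard basis vector, it contains them all. This is impossible because $c<N$. The claim for $j>0$ follows from (a), since $V$ has full support.

Now suppose $B:=B_{j+1}\ne0$. The unital subalgebra $\operatorname{St}(BV)\subset\mathbb C^N$ is spanned by the indicator vectors of the blocks of a partition of $\{1,\dots,N\}$. Let $B^{(k)}$ and $V^{(k)}$ be the projections of $B$ and $V$ to the $k$-th block. Then
$$BV=\bigoplus_kB^{(k)}V^{(k)}.$$
Within its block, each summand has full support and a one-dimensional stabilizer. By (a) and (c), no block is a singleton. Hence $\dim V^{(k)}\ge2$ for all $k$. Applying the Mirandola–Zémor theorem in each block gives
$$\dim B_j\ge\dim BV\ge\sum_k\big(\dim B^{(k)}+\dim V^{(k)}-1\big)\ge\dim B+\frac12\sum_k\dim V^{(k)}\ge\dim B_{j+1}+\frac g2 .$$
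So $\dim B_j\le\max\{c-jg/2,0\}$ for every $j$. Summing over $j$ proves the proposition. ∎

**Proof of Theorem B.** We have $\varphi(N)=(m^4+\frac12m^2)g$. By (2) and the degree hypothesis, $R_m(L)$ has rank $r\ge\varphi(N)$ and slope $-m-N/r$.

Let $F\subset R_m(L)$ have rank $s$ with $0<s<r$, and let $\delta$ be its defect. Its slope is $-m-\delta/s$, so we must show that $\delta/s>N/r$. This is clear if $\delta\ge N$.

If $\delta<N$, apply Lemma 2 and Proposition 4 to $U=F_y$. They give $s\le\varphi(\delta)$, and in particular $\delta>0$. Each term of
$$\frac{\varphi(t)}t=\sum_{j\ge0}\max\Big\{1-\frac{jg}{2t},\,0\Big\}$$
is nondecreasing in $t$. The term with $j=1$ is strictly larger at $t=N$ than at $t=\delta$. Hence
$$\frac s\delta\le\frac{\varphi(\delta)}\delta<\frac{\varphi(N)}N\le\frac rN .\qquad∎$$

## 4. Higher dimension

We now prove Theorem A. The restriction of $R_m(L)$ to a fixed curve is unstable for large $d$, because sections vanishing to order $m$ along the curve give a trivial subbundle. We therefore filter the restriction, apply Theorem B to its graded pieces, and then move the curve.

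### 4.1. Setup

We may replace $A$ by a power $A^\nu$ and treat each of the bundles $P\otimes A^i$, $0\le i<\nu$, in place of $P$. This does not change the notion of stability. So we may assume the following:

- $A$ is very ample, and any three distinct points impose independent conditions on $H^0(A)$.
- The degree $D:=(A^n)$ satisfies $D\ge\max\{2n,m+3\}$.
- Smooth complete intersections of $n-1$ members of $|A|$ have genus $g\ge2$.

Put $L=P\otimes A^d$ and $R=R_m(L)$, with $d$ large. **All implied constants depend only on $X,A,P,m$.** For a sheaf $G$ on $X$, write $e(G)=-c_1(G)\cdot A^{n-1}$. On a curve, write $e(G)=-\deg G$.

The map $H^0(L)\otimes\mathcal O_X\to\mathcal P^{m-1}(L)$ is surjective. So $R$ is a vector bundle with fibres $R_y=H^0(L\otimes\mathfrak m_y^m)$, and
$$r:=\operatorname{rk}R=\frac{Dd^n}{n!}+O(d^{n-1}),\qquad0<e(R)=O(d).$$

Suppose that $R$ is not stable. Then there is a saturated subsheaf $F\subset R$ of rank $s$ such that
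$$0<\lambda:=s/r<1,\qquad e(F)\le\lambda\,e(R).\tag{4}$$
We will derive a contradiction for large $d$. The sheaf $F$ is a subbundle of $H^0(L)\otimes\mathcal O_X$ on an open set $X^\circ$ whose complement has codimension at least two.

Consider tuples $h=(h_1,\dots,h_{n-1})\in H^0(A)^{n-1}$ that cut out transversally a smooth irreducible curve $Y=Y_h\subset X^\circ$. They form a nonempty open set. Let $\prec$ be the graded lexicographic order on $\mathbb N^{n-1}$, let $\le$ be the componentwise order, and let $\epsilon_i$ be the standard basis vectors. Put
$$L_\gamma=(L\otimes A^{-|\gamma|})|_Y,\qquad\text{so that}\qquad\chi(L_\gamma)=D(d-|\gamma|)+O(1).$$

Near a point of $Y$, trivialize $A$ and $L$, and complete $h$ to a coordinate system $(z,h)$. A section $f\in H^0(L)$ has an expansion $\sum_\gamma f_\gamma(z)h^\gamma$. Let $H_h^\gamma\subset H^0(L)$ be the subspace on which $f_\alpha=0$ for all $\alpha\prec\gamma$. Since
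$$\mathcal I_Y^k/\mathcal I_Y^{k+1}=\bigoplus_{|\gamma|=k}h^\gamma\cdot A^{-k}|_Y,$$
this subspace is independent of the local choices, and $f\mapsto f_\gamma$ defines a map
$$\operatorname{in}_\gamma\colon H_h^\gamma\to H^0(Y,L_\gamma).$$
Its kernel is the next step of the filtration. The target vanishes unless $|\gamma|\le d+O(1)$.

For $y\in Y$, define
$$U_\gamma=\operatorname{in}_\gamma(F_y\cap H_h^\gamma),\qquad s_\gamma=\dim U_\gamma,\qquad\text{so that}\qquad s=\sum_\gamma s_\gamma .$$
Let $G_\gamma$ be the image of $F|_Y\cap(H_h^\gamma\otimes\mathcal O_Y)$ in $H^0(Y,L_\gamma)\otimes\mathcal O_Y$. The sheaves $G_\gamma$ are the graded pieces of a filtration of $F|_Y$. For general $y\in Y$ we have $(G_\gamma)_y=U_\gamma$.

The spaces $F_y\cap H_h^\gamma$ are cut out by linear equations depending holomorphically on the pair $(y,h)$, so their dimensions are upper semicontinuous. **Fix a pair $(y,h)$, with $y\in Y_h$, near which all these dimensions are constant.** After moving $y$ slightly along $Y$, we may also assume that $y$ is general for each $G_\gamma$, including in the sense of Lemma 1 wherever that lemma applies.

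### 4.2. Applying the theorem for curves

For $|\beta|<m$, put $m_\beta=m-|\beta|$ and $E_\beta=R_{m_\beta}(L_\beta)$. This is a bundle on $Y$ of rank
$$r_\beta=\chi(L_\beta)-m_\beta=Dd+O(1).$$
By Theorem B, it is stable for large $d$.

If $f$ vanishes to order at least $m$ at a point of $Y$, then $f_\beta$ vanishes there to order at least $m_\beta$. Hence $G_\beta\subset E_\beta$. We write $\delta(G_\beta)=e(G_\beta)-m_\beta s_\beta$ for its defect.

**Lemma 5.** *We have $s_0\le e(F)$. Moreover, there is $\beta$ with $|\beta|<m$ such that $\sigma:=s_\beta/r_\beta$ and $c:=r_\beta-s_\beta$ satisfy*
$$\sigma\le\lambda,\qquad c>0,\qquad\delta(G_\beta)\le mc+m^2g .$$

*Proof.* We have $e(F)=\sum_\gamma e(G_\gamma)$. Each term is nonnegative, because $G_\gamma$ is a subsheaf of a trivial bundle. By Lemma 1, $e(F)\ge e(G_0)\ge ms_0\ge s_0$.

Filter $\mathcal P^{m-1}(L)$ with quotients $\operatorname{Sym}^a\Omega_X\otimes L$ for $0\le a<m$. The conormal sequence
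$$0\to(A^{-1}|_Y)^{\oplus(n-1)}\to\Omega_X|_Y\to K_Y\to0$$
then gives
$$e(R)=\sum_{|\beta|<m}\ \sum_{i=0}^{m_\beta-1}\deg(L_\beta\otimes K_Y^i)=\sum_{|\beta|<m}e(E_\beta).$$
So by (4), some $\beta$ with $|\beta|<m$ satisfies $e(G_\beta)\le\lambda\,e(E_\beta)$.

Semistability of $E_\beta$ gives $e(G_\beta)\ge\sigma\,e(E_\beta)$. Since $e(E_\beta)>0$, we get $\sigma\le\lambda<1$, and so $c>0$. Finally, by (2),
$$\delta(G_\beta)\le e(E_\beta)-m_\beta s_\beta=m_\beta c+m_\beta^2g.\qquad∎$$

Fix these $\beta$, $\sigma$ and $c$ for the rest of the proof.

### 4.3. Moving the curve

Let $V\subset H^0(Y,A|_Y)$ be the image of $H^0(X,A\otimes\mathfrak m_y)$.

**Lemma 6.** *For all $\gamma$ and $i$, we have $U_{\gamma+\epsilon_i}V\subset U_\gamma$.*

*Proof.* Let $f\in F_y\cap H_h^{\gamma+\epsilon_i}$ and $\ell\in H^0(A\otimes\mathfrak m_y)$. Let $h(t)$ be obtained from $h$ by replacing $h_i$ with $h_i+t\ell$. The curves $Y_{h(t)}$ all pass through $y$. By the choice of $(y,h)$, the spaces $F_y\cap H_{h(t)}^{\gamma+\epsilon_i}$ have constant dimension for small $t$. So $f$ extends to a holomorphic family $f(t)$ of elements of these spaces. Near $y$, write
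$$f(t)=\sum_{\alpha\succeq\gamma+\epsilon_i}f_\alpha(z,t)\,h(t)^\alpha .$$
The derivative $f'(0)$ lies in the fixed vector space $F_y$, and
$$f'(0)=\sum_\alpha\partial_tf_\alpha(z,0)\,h^\alpha+\ell\sum_\alpha\alpha_if_\alpha(z,0)\,h^{\alpha-\epsilon_i}.$$
The order $\prec$ is compatible with addition. Hence $f'(0)\in H_h^\gamma$, and
$$\operatorname{in}_\gamma f'(0)=(\gamma_i+1)\,\ell|_Y\cdot\operatorname{in}_{\gamma+\epsilon_i}f.\qquad∎$$

By Lemma 6, the set $\Sigma=\{\gamma:U_\gamma\ne0\}$ is downward closed for $\le$. Call $\gamma$ *interior* if $\gamma+D\epsilon_1\in\Sigma$. Each line parallel to $\epsilon_1$ contains at most $D$ non-interior elements of $\Sigma$. Also, if $\gamma\not\ge\beta$, then some coordinate of $\gamma$ is less than $m$. Since $|\gamma|\le d+O(1)$ on $\Sigma$, it follows that
$$\#\{\gamma\in\Sigma:\gamma\text{ is not interior, or }\gamma\not\ge\beta\}=O(d^{n-2}).\tag{5}$$

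**Lemma 7.** *Let $\gamma\ge\beta$ be interior, and put $j=|\gamma|-|\beta|$. Then*
$$s_\gamma\le\dim U_\beta(-jy)-j(D-1).$$

*Proof.* Choose a nonzero $u\in U_{\gamma+D\epsilon_1}$. The base divisor of $V$ is $y$. So a general $\ell\in V$ has divisor $y+Z$, where $Z$ consists of $D-1$ distinct points different from $y$ and from the zeros of $u$.

By our assumption on triples of points, for distinct $x,x'\in Z$ some element of $V$ vanishes at $x$ but not at $x'$. Taking products shows that $V^D$ surjects onto $H^0(A^D|_Z)$. Since $uV^D\subset U_\gamma$, the space $U_\gamma$ restricts surjectively to $Z$. The same then holds for every $U_\gamma V^i$.

For $i\ge1$, the kernel of the restriction of $U_\gamma V^i$ to $Z$ contains $\ell\,U_\gamma V^{i-1}$. By induction,
$$\dim U_\gamma V^j\ge s_\gamma+j(D-1).$$
Finally, $U_\gamma V^j\subset U_\beta(-jy)$, by Lemma 6 and because every element of $V$ vanishes at $y$. ∎

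### 4.4. Proof of Theorem A

**Step 1: $\lambda$ is bounded away from zero.** Lemma 6 gives $U_\gamma V^{|\gamma|}\subset U_0$. Since $\dim V\ge2$, we have $\dim V^k\ge k+1$. So every $\gamma\in\Sigma$ satisfies $s_\gamma\le s_0$ and $|\gamma|<s_0$. Together with Lemma 5 and (4), this gives
$$\lambda r=s\le s_0^n\le e(F)^n\le\lambda^ne(R)^n .$$
Hence $\lambda^{n-1}\ge r/e(R)^n$, which is bounded below by a positive constant.

**Step 2: $c\le d+O(1)$.** Every $s_\gamma$ is $O(d)$, so the indices counted in (5) contribute $O(d^{n-1})$ to $s$. For the other indices, Lemma 7 gives $s_\gamma\le s_\beta-j(D-1)$. Therefore
$$s\le\sum_{j\ge0}\binom{j+n-2}{n-2}\max\{s_\beta-j(D-1),0\}+O(d^{n-1})=\frac{s_\beta^n}{n!\,(D-1)^{n-1}}+O(d^{n-1}).$$
Divide by $r$, and use $s_\beta=\sigma Dd+O(1)$ and $\sigma\le\lambda$. We obtain
$$\lambda\le\sigma\Big(\frac{\sigma D}{D-1}\Big)^{n-1}+O(1/d)\le\lambda\Big(\frac{\sigma D}{D-1}\Big)^{n-1}+O(1/d).$$
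By Step 1, this forces $\sigma\ge1-1/D-O(1/d)$. Thus $c=(1-\sigma)r_\beta\le d+O(1)$.

**Step 3: the codimension $c$ persists in the higher pieces.** By Lemma 5, Step 2 and the inequality $D\ge m+3$,
$$s_\beta-\delta(G_\beta)\ge r_\beta-(m+1)c-m^2g\ge2d-O(1).$$
Let $\gamma\ge\beta$ be interior with $|\gamma|\ge m$. Then $j=|\gamma|-|\beta|$ satisfies $m_\beta\le j\le d+O(1)$. For large $d$, Lemma 1 therefore applies to $G_\beta\subset R_{m_\beta}(L_\beta)$ with $t=j-m_\beta$. It gives $\dim U_\beta(-jy)=s_\beta+m_\beta-j$. By Lemma 7,
$$s_\gamma\le s_\beta+m_\beta-jD=\chi(L_\beta)-c-jD=\chi(L_\gamma)-c.\tag{6}$$

**Step 4: counting the corank of $F$.** Put $\widetilde U_\gamma=\operatorname{in}_\gamma(R_y\cap H_h^\gamma)$. This space contains $U_\gamma$, and
$$r-s=\sum_\gamma\big(\dim\widetilde U_\gamma-s_\gamma\big).$$

By Serre vanishing and the Koszul resolution of $\mathcal O_Y$, there is a constant $d_1$, independent of $Y$, such that $H^0(X,P\otimes A^k)\to H^0(Y,(P\otimes A^k)|_Y)$ is surjective for all $k\ge d_1$. If $|\gamma|\ge m$, then $h^\gamma H^0(L\otimes A^{-|\gamma|})\subset R_y\cap H_h^\gamma$. Consequently
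$$\widetilde U_\gamma=H^0(Y,L_\gamma)\qquad\text{for }m\le|\gamma|\le d-d_1 .$$

Let $T$ be the set of $\gamma\ge\beta$ such that

- $m\le|\gamma|\le d-d_1$ and $\chi(L_\gamma)\ge c$, and
- either $\gamma$ is interior or $\gamma\notin\Sigma$.

Every $\gamma\in T$ satisfies $\dim\widetilde U_\gamma-s_\gamma\ge c$. For interior $\gamma$ this follows from (6), and otherwise it holds because $s_\gamma=0$. Hence
$$c\,|T|\le r-s=(1-\lambda)r\le(1-\sigma)r=\frac{cr}{r_\beta}.$$
Since $c>0$, we conclude that
$$|T|\le\frac r{r_\beta}=\frac{d^{n-1}}{n!}+O(d^{n-2}).\tag{7}$$

On the other hand, Step 2 shows that $\chi(L_\gamma)\ge c$ whenever $|\gamma|\le(1-1/D)d-O(1)$. Counting lattice points and using (5), we get
$$|T|\ge\Big(1-\frac1D\Big)^{n-1}\frac{d^{n-1}}{(n-1)!}-O(d^{n-2}).\tag{8}$$

Together, (7) and (8) give $n(1-1/D)^{n-1}\le1+O(1/d)$. But $D\ge2n$, so
$$n\Big(1-\frac1D\Big)^{n-1}\ge n\Big(1-\frac{n-1}{2n}\Big)=\frac{n+1}2\ge\frac32 .$$
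This is a contradiction for large $d$, so $R_m(L)$ is stable.

Slope stability is preserved by dualizing and by twisting with a line bundle. The case $m=2$ therefore gives the stability of $\mathcal N=R_2(L)^\vee\otimes L$. ∎
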